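\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\la}{\mathfrak{a}}
\newcommand{\e}{\varepsilon}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\dist}{\mathrm{dist}}

\title{The essential bass notes of arithmetic hyperbolic manifolds\\ of dimensions four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $d=4,5$, we show that the essential bass notes of towers over a closed arithmetic hyperbolic $d$-manifold of simplest type are dense in $\big[0,\frac{(d-1)^2}{4}\big]$. In particular there are arbitrarily large closed hyperbolic $4$-manifolds with boundedly many eigenvalues below $\frac94-\e$. Principal congruence towers cannot get past $2$.
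\end{abstract}

\tableofcontents

\section{Introduction}

\begin{thm}\label{thm:main}
Let $d\in\{4,5\}$, let $M$ be a closed arithmetic hyperbolic $d$-manifold of simplest type, and let
\[
\mathsf{BASS}_{\ess}(M)=\{\,\lambda_{\ess}(\mathcal T)\,:\,\mathcal T\text{ is a tower over }M\,\}.
\]
The closure of $\mathsf{BASS}_{\ess}(M)$ is the interval $\big[0,\frac{(d-1)^2}{4}\big]$.
\end{thm}

A \emph{tower} over $M$ is a sequence of connected finite covers $M\leftarrow M_0\leftarrow M_1\leftarrow\cdots$ with volumes tending to infinity. Its \emph{essential bass note} is
\[
\lambda_{\ess}(\mathcal T)=\lim_{k\to\infty}\lim_{j\to\infty}\lambda_k(M_j),
\]
where $0=\lambda_0<\lambda_1\le\cdots$ are the Laplace eigenvalues. This is the threshold below which the number of eigenvalues stays bounded along the tower. Simplest type is defined in \S\ref{sec:setup}; every arithmetic $4$-manifold has it.

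The question belongs to Sarnak's program on the spectra of locally uniform geometries \cite{Sarnak}. Four comments place the theorem in context.

\underline{0.} The right endpoint is the bottom of the spectrum of $\HH^d$. By Cheng's comparison theorem \cite{Cheng}, no tower has a larger essential bass note.

\underline{1.} For surfaces, Hide and Magee \cite{HM} reached the endpoint $\frac14$. Magee \cite{Magee} then showed that all of $[0,\frac14]$ consists of limit points of arithmetic bass notes, and Hide and Petri \cite{HP} did this for closed surfaces.

\underline{2.} For $d\geq4$ there is an obstacle that surfaces do not have. The quotient of $\HH^d$ by the group of a closed totally geodesic hypersurface has bottom of spectrum $d-2<\frac{(d-1)^2}{4}$. As a result, towers of principal congruence covers have $\lambda_{\ess}\le d-2$. This is the failure of the naive Ramanujan conjecture described by Burger, Li and Sarnak \cite{BLS}; see Bergeron and Clozel \cite{BC} for the matching lower bound. The towers constructed here do strictly better.

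\underline{3.} We do not prove that $\lambda_1$ itself can approach $\frac{(d-1)^2}{4}$. The first manifold of our tower depends on the accuracy required, and it may have small eigenvalues. We show that no further ones need appear.

Theorem \ref{thm:main} comes from a result valid in every dimension $d\ge4$. The \emph{new bass note} of a covering $Y'\to Y$ is the least eigenvalue on functions orthogonal to those lifted from $Y$. Put
\[
\beta=\min\Big(2,\frac{d-1}{2}\Big),\qquad
\Lambda_d=\beta(d-1-\beta)=
\begin{cases}\frac{(d-1)^2}{4}&d=4,5,\\ 2d-6&d\ge5.\end{cases}
\]

\begin{thm}\label{thm:covers}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and dimension $d\ge4$, and let $\e>0$. There is a finite cover $M_0$ of $M$ with the following property. For every $\lambda\in[0,\Lambda_d]$, every connected finite cover $Y$ of $M_0$ has connected finite covers, of arbitrarily large degree, whose new bass note is within $\e$ of $\lambda$.
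\end{thm}

\underline{Remark.} The covers are built by bending. We deform a representation of $\pi_1(M_0)$ into $\SL_N(\F_p)$ along many crossing hypersurfaces at once, with random parameters. The group of a bending hypersurface always has small image, so it is the source of the obstacle $d-2$. We therefore bend along two unrelated systems of hypersurfaces, and let the two representations act on $\SL_N(\F_p)$ from the left and from the right. Only subspaces of codimension two escape both systems. These are harmless for $d\le5$, and they account for $2d-6$ in general. We do not know whether $2d-6$ can be improved for $d\ge6$.

\subsection{Related works}

\textbf{Surfaces.} Random covers of a closed surface have near optimal new spectral gap by Magee, Puder and van Handel \cite{MPvH}. He, Sun and Wu \cite{HSW} recently obtained $\lambda_1>\frac14$ in every large genus.

\textbf{Higher dimensions.} Magee and Thomas \cite{MT} constructed strongly convergent unitary representations of virtually special groups. These give flat bundles with near optimal gap, but not covering spaces. For covers, the closest work is by Hide, Petri, Roig-Sanchis and Thomas \cite{HPRT}. They use a virtually free quotient of a Kleinian group to fill a proper subinterval of $[0,1]$ with limits of bass notes of arithmetic $3$-orbifolds. We do not use strong convergence or free quotients.

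\textbf{Methods.} Several ingredients are borrowed.
\begin{itemize}
\item Filling an interval by small moves between two extremes is the strategy of Alon--Wei \cite{AW} and Magee \cite{Magee}.
\item Bending is due to Thurston and to Johnson--Millson \cite{JM}. Millson \cite{Millson} used hypersurfaces with polynomial coefficients, and Ballas--Long \cite{BL} used bending to obtain Zariski dense images. A polynomial vanishing on a finite set of inner products is a standard tool for spherical codes \cite{DGS}.
\item Lemma \ref{lem:few} is a girth estimate in the tradition of \cite{SX,BG}. Lemma \ref{lem:mix} uses quasirandomness as in \cite{Gowers}.
\item The polynomial extrapolation in \S\ref{sec:gap} is modeled on \cite{CGTV}.
\end{itemize}

\subsection*{Notation}
We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\rm HS}$ for the Hilbert--Schmidt norm. Entropy $h(\mu)$ refers to the time-one map of the geodesic flow.

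\section{Set up}\label{sec:setup}

Let $k$ be a totally real field with integers $\OO$. Let $Q$ be a quadratic form on $k^{d+1}$ that has signature $(d,1)$ at the identity embedding and is positive definite at the others. Write $v\cdot w$ for the bilinear form, so $Q(v)=v\cdot v$. Let $\HH^d$ be a sheet of $\{Q=-1\}$ and $G=\SO^\circ(Q,\R)$. A manifold is of \emph{simplest type} if its group is commensurable with some $\SO(Q,\OO)$. Since $M$ is closed and $d\ge4$, we have $k\ne\mathbb Q$, so $Q$ is anisotropic over $k$. Fix a torsion-free subgroup $\Gamma_0\le G\cap\SO(Q,\OO)$ of finite index in $\pi_1(M)$.

\underline{Walls}

A vector $v$ with $Q(v)>0$ defines a \emph{wall} $W_v=v^\perp\cap\HH^d$. Fix a value $a>0$ taken by $Q$ on $k^{d+1}$. The $k$-points are dense in the real quadric $\mathcal Q=\{Q=a\}$, and $\Gamma_0\backslash T^1\HH^d$ is compact. So there is a finite union $\VV_1$ of $\Gamma_0$-orbits in $\mathcal Q\cap k^{d+1}$ such that every geodesic crosses one of its walls transversally. The vectors of $\VV_1$ have bounded denominators, and their other Galois conjugates are bounded. Hence the walls form a locally finite family, and
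\[
Z=\{\,v\cdot w\,:\,v,w\in\VV_1,\ |v\cdot w|\le a\,\}
\]
is finite. It contains $v\cdot w$ whenever $W_v\cap W_w\neq\emptyset$.

An element $g\in\SO(Q,k)$ will be chosen in \S\ref{sec:geodesics}. It acts isometrically on $\HH^d$ by $x\mapsto\pm gx$. Put $\VV_2=g\VV_1$ and $\Gamma_1=\Gamma_0\cap g\Gamma_0g^{-1}$. We treat $\VV_1$ and $\VV_2$ as disjoint sets, and often call their elements walls. For a subgroup $\Gamma\le\Gamma_1$ of finite index, consider the condition

\begin{description}
\item[Sep$(L)$] If $v\in\VV_1\sqcup\VV_2$, $\gamma\in\Gamma$ and $\dist(W_v,\gamma W_v)\le2L$, then $\gamma v=v$.
\end{description}

It holds for the congruence subgroup of any large enough level $q\in\mathbb N$. Indeed, $v\cdot\gamma v-a$ lies in $q$ times a fixed fractional ideal, and its conjugates are bounded in terms of $L$. So it vanishes. Then $Q(v-\gamma v)=0$, and $\gamma v=v$.

\underline{Transvections}

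Let $F(x)=\prod_{z\in Z}(x-z)$. Let $V$ be the real span of the functions $u_v(w)=F(v\cdot w)$ on $\mathcal Q$, for $v\in\mathcal Q$. This is a non-trivial finite-dimensional representation $\rho_0$ of $\SO(Q)$, defined over $k$. Put $N=\dim V\geq d+1$ and $n=N^2-1$. The rule $\langle u_v,f\rangle=f(v)$ defines an invariant non-degenerate symmetric form on $V$. Let
\[
E_vf=\langle u_v,f\rangle\,u_v .
\]
Then $E_{\gamma v}=\rho_0(\gamma)E_v\rho_0(\gamma)^{-1}$, and $\operatorname{tr}E_v=F(a)=0$. By the choice of $F$,
\begin{equation}\label{eq:commute}
E_vE_w=0\qquad\text{if }v,w\in\VV_i\text{ and }W_v\cap W_w\ne\emptyset .
\end{equation}

\begin{lem}\label{lem:generate}
If $v$ ranges over a non-empty open subset of $\mathcal Q$, the $E_v$ generate the Lie algebra $\mathfrak{sl}(V)$.
\end{lem}

\begin{proof}
By analyticity, their span contains $E_v$ for all $v\in\mathcal Q$. Identify $\Lambda^2V$ with $\mathfrak{so}(V)$. Then $[E_v,E_w]=F(v\cdot w)\,u_v\wedge u_w$, and $F(v\cdot w)\ne0$ for a dense set of pairs. So the algebra contains $\mathfrak{so}(V)$. The traceless self-adjoint maps form an irreducible $\mathfrak{so}(V)$-module complementary to $\mathfrak{so}(V)$, and $E_v$ is a non-zero element of it.
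\end{proof}

\underline{The covers}

Let $\Gamma\le\Gamma_1$ have finite index and put $M_0=\Gamma\backslash\HH^d$. Fix a $k$-basis of $V$. Let $\p$ be a prime of $k$ with residue field $\F_p$, $p$ a large prime. The matrices $\rho_0(\gamma)$ and $E_v$, for $\gamma\in\Gamma_1$ and $v\in\VV_i$, can then be reduced modulo $\p$. Put $S=\SL_N(\F_p)$. Let
\[
\mathcal W=\Gamma\backslash(\VV_1\sqcup\VV_2),\qquad t\in\F_p^{\mathcal W}.
\]
We say $v$ \emph{separates} $x,y\in\HH^d$ if $\epsilon_v=\mathbf 1\{y\cdot v>0\}-\mathbf 1\{x\cdot v>0\}$ is non-zero. Define
\[
h_i(x,y)=\prod_{v\in\VV_i\text{ separating }x,y}(1+\epsilon_vt_vE_v)\in S .
\]
The factors are taken in the order in which the segment $[x,y]$ meets the walls. Ties do not matter, by \eqref{eq:commute}.

We have $h_i(x,y)h_i(y,z)=h_i(x,z)$. This is clear if $y\in[x,z]$. It follows from \eqref{eq:commute} if the three points lie in a ball that only meets walls through its center. The general case follows by subdividing the triangle. Also $h_i(\gamma x,\gamma y)=\rho_0(\gamma)h_i(x,y)\rho_0(\gamma)^{-1}$ for $\gamma\in\Gamma$. So, for a fixed $o\in\HH^d$,
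\[
\rho_i(\gamma)=h_i(o,\gamma o)\rho_0(\gamma),\qquad i=1,2,
\]
are homomorphisms $\Gamma\to S$. Let $\Gamma$ act on $S$ by $x\mapsto\rho_1(\gamma)x\rho_2(\gamma)^{-1}$.

Given a connected finite cover $Y$ of $M_0$, let $Y_t\to Y$ be the associated covering with fiber $S$. Let $\lambda(t)$ be its new bass note. Write $\tau$ for the permutation representation of $\Gamma$ on the fiber of $Y\to M_0$. By Peter--Weyl, the new spectrum is that of the flat bundles on $M_0$ with holonomy
\begin{equation}\label{eq:bundle}
(\pi\circ\rho_1)\otimes(\bar\pi\circ\rho_2)\otimes\tau ,
\end{equation}
where $\pi$ runs over the non-trivial irreducible representations of $S$.

\section{Mixing geodesics}\label{sec:geodesics}

A wall \emph{cuts} a geodesic segment if the endpoints lie on opposite sides of it, each at distance more than $2$. Let $v_1,\dots,v_m$ be the walls of $\VV_i$ that cut a segment, in order. The segment is \emph{$i$-mixing} if the polynomial map
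\[
(t_1,\dots,t_m)\mapsto(1+t_1E_{v_1})\cdots(1+t_mE_{v_m})
\]
has Zariski dense image in $\SL(V)$. This property is preserved by reversing or lengthening the segment. By \eqref{eq:commute} it is an open condition. A segment is \emph{bad} if it is neither $1$-mixing nor $2$-mixing.

\begin{prop}\label{prop:bad}
For every $\e>0$ there is a choice of $g$ such that the following holds for all large $r$. At each $x\in\HH^d$, the directions of bad segments of length $r$ have visual measure at most $e^{-(2-\e)r}$.
\end{prop}

We use three facts about the geodesic flow of a closed hyperbolic manifold.

\underline{A.} Suppose an ergodic measure $\mu$ gives positive mass to the geodesics in the image of a $j$-dimensional totally geodesic subspace of $\HH^d$. Then $h(\mu)\le j-1$. Indeed, a set of positive measure is covered by $O_\delta(e^{(j-1)r})$ Bowen $(r,\delta)$-balls, and Katok's entropy formula \cite[Thm.~1.1]{Katok} applies.

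\underline{B.} Entropy is upper semicontinuous on invariant probability measures \cite{Bowen}.

\underline{C.} Given $(r,\delta)$-separated sets $X_r$, some limit of the uniform measures on their orbit segments of length $r$ has entropy at least $\limsup\frac1r\log|X_r|$ \cite[Lemma 4.5.2]{KH}.

Let $\Omega_i\subset T^1\HH^d$ be the set of vectors whose geodesic contains no $i$-mixing segment. It is closed and flow invariant, and $\Omega_2=g\Omega_1$.

\begin{lem}\label{lem:exceptional}
For each $\e>0$ there is a finite union $\mathcal F$ of $\Gamma_0$-orbits of $k$-rational hyperplanes with the following property. If $\mu$ is ergodic on $\Gamma_0\backslash\Omega_1$ and $h(\mu)\ge d-3+\e$, then $\mu$-almost every geodesic lifts into a hyperplane of $\mathcal F$.
\end{lem}

\begin{proof}
Let $c$ be a geodesic in $\Omega_1$ that is recurrent modulo $\Gamma_0$ in both time directions. Let $\la(c)\neq0$ be the Lie algebra generated by the $E_v$ with $v\in\VV_1$ crossing $c$ transversally. For some $r$ it is generated by walls that cut $c[-r,r]$. Hence
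\begin{equation}\label{eq:semi}
\la(c')\supseteq\la(c)\qquad\text{whenever $\dot c'(0)$ is close enough to $\dot c(0)$.}
\end{equation}
By recurrence there are $\gamma_j\in\Gamma_0$ and $s_j\to\pm\infty$, as $j\to\pm\infty$, with $\gamma_j^{-1}\dot c(s_j)$ this close to $\dot c(0)$. Comparing dimensions in \eqref{eq:semi} shows that $\gamma_j$ lies in the stabilizer $H\le\Gamma_0$ of $\la(c)$. So both ends of $c$ are limit points of $H$. Moreover, $c$ has infinitely many disjoint segments whose cutting walls generate $\la(c)$.

It follows that $\la(c)\ne\mathfrak{sl}(V)$. Suppose otherwise, and let $X$ be the Zariski closure of the image of the product map for the first few of these segments. It is irreducible. If the next segment does not increase $\dim X$, then $X$ is stable under right multiplication by each of the new groups $1+\R E_v$, so $X=\SL(V)$. Thus $n$ segments would make $c$ mixing.

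Let $P(c)$ be the smallest totally geodesic subspace whose boundary contains the limit set of $H$. It contains $c$. It is determined by $\la(c)$, so only countably many subspaces occur. If $\dim P(c)\ge2$, the Zariski closure of $H$ in $\mathrm{Isom}(P(c))$ contains the identity component \cite{CG}. If $P(c)=\HH^d$, then $\la(c)$ is $G$-invariant, which contradicts Lemma \ref{lem:generate}. So $\dim P(c)\le d-1$.

Call $c$ \emph{rich} if $P(c)$ is a hyperplane $W_e$. In this case $\la(c)$ is invariant under $G_e=\SO^\circ(e^\perp)$. The line $\R e$ is the fixed space of a finite index subgroup of $H$, so it is $k$-rational.

We claim that $P$ is locally constant on rich geodesics. Let $c,c'$ be rich and close, with $P(c)=W_e\ne W_{e'}=P(c')$. Pick $v\in\VV_1$ crossing $c$ transversally. By \eqref{eq:semi}, $\la(c')$ contains $E_w$ for all $w\in G_{e'}G_ev$. The projection of $v$ to $e^\perp$ is spacelike, so $w\cdot e'$ takes an interval of values on the connected orbit $G_ev$. For all but at most two values, the $G_{e'}$-orbits are open in the corresponding level set of $w\cdot e'$ in $\mathcal Q$. So $G_{e'}G_ev$ has interior in $\mathcal Q$. This contradicts Lemma \ref{lem:generate} and proves the claim.

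Let $\mu$ be ergodic on $\Gamma_0\backslash\Omega_1$ with $h(\mu)>d-3$. By Poincar\'e recurrence and fact A, almost every geodesic is rich. By ergodicity, the orbit $\Gamma_0P(c)$ is almost surely constant.

Suppose measures $\mu_j$ of entropy at least $d-3+\e$ gave pairwise distinct orbits. Pass to a limit $\mu$. By fact B and ergodic decomposition, the support of $\mu$ contains a rich vector $\dot c(0)$. Every neighborhood of it has positive $\mu_j$-measure for large $j$. By the claim, $\mu_j$ then gives the orbit $\Gamma_0P(c)$ for all large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bad}]
Take $\mathcal F$ from Lemma \ref{lem:exceptional} with $\e/3$. By Proposition \ref{prop:g}, we can choose $g$ with $g\mathcal F\cap\mathcal F=\emptyset$.

Suppose an ergodic measure on $\Gamma_1\backslash(\Omega_1\cap\Omega_2)$ has entropy at least $d-3+\e/3$. Entropy is unchanged under finite coverings. So almost every geodesic lifts into both a hyperplane of $\mathcal F$ and one of $g\mathcal F$. These intersections form a countable family of subspaces of dimension $d-2$, contradicting fact A. Hence every invariant measure on this set has entropy at most $d-3+\e/3$.

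Apply fact C to separated sets of initial vectors of bad segments of length $r$ in $\Gamma_1\backslash T^1\HH^d$. Subsegments of bad segments are bad, and mixing is an open condition. So the limit measure is supported on $\Gamma_1\backslash(\Omega_1\cap\Omega_2)$. Such sets therefore have at most $e^{(d-3+\e/2)r}$ elements for large $r$.

Directions at $x$ with mutual angles at least $e^{-r}$ are $(r,\delta)$-separated for a fixed $\delta>0$. So the bad directions are covered by $e^{(d-3+\e/2)r}$ caps, each of measure $O(e^{-(d-1)r})$.
\end{proof}

\section{Steps and paths}\label{sec:steps}

Fix $0<\e<\frac14$ and the corresponding $g$. Let $K\le G$ be the stabilizer of $o$. Let $a_r$ be the translation by $r$ along a geodesic through $o$, and let $K_0\subset K$ consist of the elements that turn its direction at $o$ by at most $\pi/16$. For large $R$, let $\nu$ be the law of $k_1a_rk_2$, where $k_1,k_2\in K_0$ and $r\in[R,R+1]$ are independent and uniform. It has a bounded, compactly supported density. Write $b_*(x,y)$ for this density at $x^{-1}y$.

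A \emph{step} is a pair $(x,y)\in G^2$ with $b_*(x,y)>0$, and its segment is $[xo,yo]$. A \emph{path} is a sequence of consecutive steps. The segments of a path turn by at most $\pi/8$ at each vertex.

\begin{lem}\label{lem:once}
If a wall cuts one step of a path, it meets no other step of the path.
\end{lem}

\begin{proof}
Let $\delta$ be the signed distance to the wall, increasing along the given step. Let $\vartheta$ be the angle between the path and $\nabla\delta$. Along a geodesic, $\cosh\delta\,\sin\vartheta$ is constant. At the end of the step $\delta>2$, so $\sin\vartheta\le1/\cosh2$ and $\vartheta\le\pi/8$. After the turn, $\vartheta\le\pi/4$. Along the next step $\delta$ therefore increases, by at least $R/\sqrt2\ge\sqrt2$. At its end $\sin\vartheta\le\sin(\pi/4)/\cosh\sqrt2<\sin(\pi/8)$. Continue by induction, and argue in the same way backwards.
\end{proof}

Fix $\pi\neq1$, and let $\mathcal H$ be the space of $\pi\otimes\bar\pi\otimes\tau$. Put
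\[
U(x,y)=\pi(h_1(xo,yo))\otimes\bar\pi(h_2(xo,yo))\otimes1,\qquad
\sigma_0(\gamma)=\pi(\rho_0(\gamma))\otimes\bar\pi(\rho_0(\gamma))\otimes\tau(\gamma).
\]
Lift the bundle \eqref{eq:bundle} to $\Gamma\backslash G$. Multiplication by $U(1,x)^{-1}$ identifies its $L^2$ sections with the functions $f:G\to\mathcal H$ satisfying $f(\gamma x)=\sigma_0(\gamma)f(x)$. This space does not depend on $t$. We identify it with $L^2(\DD)\otimes\mathcal H$, where $\DD\subset G$ is a bounded fundamental domain for $\Gamma$.

For a bounded $\Gamma$-invariant kernel $b\ge0$, supported at bounded distance from the diagonal, let
\[
T_bf(x)=\int_Gb(x,y)\,U(x,y)f(y)\,dy .
\]
Products and adjoints of these operators correspond to compositions and transposes of kernels. On $\DD\times\DD$, the kernel of $T_b$ is
\begin{equation}\label{eq:kernel}
\sum_{\gamma\in\Gamma}b(x,\gamma y)\,U(x,\gamma y)\sigma_0(\gamma).
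\end{equation}
The operator $A=T_{b_*}$ is the average of right translations with respect to $\nu$. A \emph{restricted step operator} is obtained by restricting $b_*$ to a measurable $\Gamma$-invariant set of steps. By the Schur test, it has norm at most $1$.

A step has \emph{type} $1$ if its segment is $1$-mixing, type $2$ if it is $2$-mixing but not $1$-mixing, and type $0$ if it is bad. Correspondingly $A=A_0+A_1+A_2$. Put
\[
\theta=e^{-(\beta-2\e)R}.
\]
We fix $R$ so large that $2\theta\le1$ and the following two statements hold.
\begin{enumerate}
\item[(i)] The scalar kernel $b_*$ has norm at most $\theta$ on $L^2(G)$.
\item[(ii)] Every restricted step operator that uses only steps of type $0$ has norm at most $\theta$.
\end{enumerate}
Both are possible because $\nu$ is at most a constant, independent of $R$, times its bi-$K$-invariant average. That average has norm $O(Re^{-(d-1)R/2})$ on $L^2(G)$, which gives (i). Proposition \ref{prop:bad} and the Schur test give (ii).

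\underline{Designated walls}

Consider a step of type $i\ne0$. Regard $\Phi=h_i(xo,yo)$ as a polynomial map over $k$, with one variable for each separating wall. It is dominant even when the variables of the non-cutting walls are set to zero. So there are $n=\dim\SL_N$ cutting walls $v$ for which
\[
J=\det\big(\Phi^{-1}\partial\Phi/\partial t_v\big)_v
\]
is a non-zero polynomial. We call these the \emph{designated} walls of the step. We choose them $\Gamma$-equivariantly, in a way that depends only on the list of separating walls, their signs, and which of them cut. Modulo $\Gamma$ there are finitely many such data.

\underline{Labels}

Let $\ell$ be a large integer, put $s=\lfloor\sqrt\ell\rfloor$, and assume \textbf{Sep}$(\ell(R+1))$. Then distinct walls meeting a path of $\ell$ steps are distinct in $\mathcal W$.

Fix a word $\omega\in\{0,1,2\}^\ell$. Mark every $s$-th non-zero letter, and let $m\le\ell/s$ be the number of marks. Given a \emph{labeling} $\xi:\mathcal W\to\{0,1,\dots,m\}$, restrict the factors of $A_{\omega_1}\cdots A_{\omega_\ell}$ as follows.
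\begin{itemize}
\item At an unmarked letter, keep the steps whose separating walls, in both systems, all have label $0$.
\item At the $j$-th marked letter, keep the steps whose designated walls have label $j$ and whose other separating walls have label $0$.
\end{itemize}
The result is a product
\begin{equation}\label{eq:product}
\Pi_{\omega,\xi}=B_1X_1B_2X_2\cdots B_mX_mB_{m+1},
\end{equation}
where $X_j$ comes from the $j$-th marked letter. Each block $B_j$ comes from fewer than $s$ non-zero letters and any number of zeros. The blocks depend only on the variables $t_w$ of label $0$. The operator $X_j$ depends only on those of labels $0$ and $j$.

\section{Probabilistic input}\label{sec:prob}

Now let $t$ be uniformly random and let $p\to\infty$. Constants $C$ may depend on everything fixed so far, including $\Gamma$, $\ell$ and $Y$, but not on $p$, $\pi$ or $t$. The exponents $\alpha$ and $c$ below do \emph{not} depend on $\Gamma$, $\ell$ or $Y$.

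\begin{lem}\label{lem:event}
There is $\alpha\in(0,\frac14]$ such that the following hold with probability tending to one.
\begin{description}
\item[Non-central] For $i=1,2$, all $x,y\in\DD$, and all $\gamma\in\Gamma\setminus\{1\}$ with $\dist(o,\gamma o)\le\alpha\log p$, the matrix $h_i(xo,\gamma yo)\rho_0(\gamma)$ is not scalar.
\item[Non-degenerate] For every step of non-zero type, $J$ remains a non-zero polynomial over $\F_p$ in the designated variables when its other variables are given their values.
\end{description}
\end{lem}

\begin{proof}
Since $G$ is simple, $\rho_0(\gamma)$ is not scalar for $\gamma\neq1$. So it has a non-zero off-diagonal entry, or a non-zero difference of diagonal entries. After clearing a fixed denominator, this is an algebraic integer of norm $O(e^{C_0\dist(o,\gamma o)})$, where $C_0$ depends only on $k$ and $\rho_0$. Take $\alpha\le\min\big(\frac1{2C_0},\frac1{2(d-1)}\big)$. Then $\rho_0(\gamma)$ is not scalar modulo $\p$.

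The matrix in question is a polynomial in $t$ of degree at most $C\log p$, and equals $\rho_0(\gamma)$ at $t=0$. By the Schwartz--Zippel lemma, it is scalar with probability at most $C(\log p)/p$. There are at most $Cp^{1/2}$ elements $\gamma$. For each one, at most $C$ polynomials arise as $x,y$ vary, because
\[
h_i(xo,\gamma yo)\rho_0(\gamma)=h_i(xo,o)\rho_i(\gamma)h_i(o,yo).
\]
This proves the first statement. For the second, apply Schwartz--Zippel to a non-zero coefficient of each of the finitely many polynomials $J$.
\end{proof}

Let $\pi_1$ and $\pi_2$ denote the actions of $S$ on the first and second tensor factors of $\mathcal H$. For an operator $T$ on $L^2(\DD)\otimes\mathcal H$, put
\[
\PP_i(T)=\frac1{|S|}\sum_{h\in S}\pi_i(h)^*\,T\,\pi_i(h).
\]
This map preserves operator inequalities. By Schur's lemma, it replaces the $i$-th factor of an elementary tensor by its normalized trace. We use Gluck's theorem \cite{Gluck}: for large $p$, every non-trivial irreducible $\pi$, and every non-central $h\in S$,
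\begin{equation}\label{eq:gluck}
|\operatorname{tr}\pi(h)|\le Cp^{-1/2}\dim\pi .
\end{equation}

If $B$ is a product of $l$ restricted step operators, $1\le l\le\ell$, split it as
\[
B=B^\flat+B^\sharp,\qquad B^\sharp=B\,\mathbf 1\{|B|>(2\theta)^l\}.
\]
Both parts have norm at most $\|B\|$, and $\|B^\flat\|\le(2\theta)^l$.

\begin{lem}\label{lem:few}
Let $c=\frac{\alpha}{4(R+1)}$. If \textbf{Non-central} holds, then $\|\PP_i(B^{\sharp*}B^\sharp)\|\le Cp^{-c}$ for $i=1,2$.
\end{lem}

\begin{proof}
Let $r=\big\lfloor\frac{\alpha\log p}{4l(R+1)}\big\rfloor$. Since $\|B\|\le1$,
\[
B^{\sharp*}B^\sharp\le(2\theta)^{-2lr}(B^*B)^r .
\]
Write $(B^*B)^r=T_b$ and apply $\PP_i$ to \eqref{eq:kernel}. The term $\gamma=1$ is dominated pointwise by $b$, so it has norm at most $\theta^{2lr}$ by (i). For large $p$, the other terms have $\dist(o,\gamma o)\le\alpha\log p$. By \eqref{eq:gluck}, their sum is dominated by $Cp^{-1/2}\sum_\gamma b(x,\gamma y)$. By the Schur test it has norm at most $Cp^{-1/2}$. As $\theta\ge e^{-2R}$, we get
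\[
\|\PP_i(B^{\sharp*}B^\sharp)\|\le4^{-lr}+Cp^{-1/2}e^{4Rlr}\le Cp^{-c}+Cp^{\alpha-1/2}\le Cp^{-c}.\qedhere
\]
\end{proof}

Fix $\omega$ and $\xi$. Call an assignment of the variables of label $0$ \emph{good} if it extends to some $t$ satisfying both conclusions of Lemma \ref{lem:event}. The assignment is good with probability tending to one. Write $\E'$ for expectation over the variables of non-zero label.

\begin{lem}\label{lem:mix}
For a good assignment and $j\le m$, we have $\big\|\E'\big[X_j^*B_j^{\sharp*}B_j^\sharp X_j\big]\big\|\le Cp^{-c}$.
\end{lem}

\begin{proof}
Let the $j$-th marked letter be $i$. Split \eqref{eq:kernel} for $X_j$ according to $\gamma$ and the wall data of the step. This writes $X_j$ as a sum of at most $C$ terms $\pi_i(\Phi)X'$. Here $\|X'\|\le C$, the operator $X'$ does not depend on the variables of label $j$, and $\Phi\in S$ is a polynomial in $n$ distinct variables of label $j$. Its Jacobian $J$ is not identically zero.

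The event $J=0$ has probability at most $C/p$. A point with $J\ne0$ is isolated in its fiber, so by B\'ezout's theorem each fiber contains at most $C$ such points. Thus for every $h\in S$,
\[
\mathbb P(\Phi=h,\ J\ne0)\le Cp^{-n}\le C/|S| .
\]
For $T=B_j^{\sharp*}B_j^\sharp$, which depends only on label $0$, it follows that
\[
\E'[\pi_i(\Phi)^*\,T\,\pi_i(\Phi)]\le C\,\PP_i(T)+C/p .
\]
Now use Lemma \ref{lem:few} and the inequality $(\sum_{u=1}^qT_u)^*(\sum_{u=1}^qT_u)\le q\sum_{u=1}^qT_u^*T_u$.
\end{proof}

\section{Probabilistic spectral gap}\label{sec:gap}

\begin{prop}\label{prop:gap}
For every $\e'>0$ there are $g$ and $L$ such that, if $\Gamma$ satisfies \textbf{Sep}$(L)$, then for every $Y$,
\[
\mathbb P\big(\lambda(t)\ge\Lambda_d-\e'\big)\to1\qquad\text{as }p\to\infty .
\]
\end{prop}

\begin{proof}
Keep the notation of \S\S\ref{sec:steps}--\ref{sec:prob} and fix an integer $k_0>n/c$. The parameters are chosen in the order $\e$, $g$, $R$, $k_0$, $\ell$, $\Gamma$, $Y$, $p$.

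\underline{Labeled products}

Fix $\omega$ and $\xi$. In \eqref{eq:product}, expand $B_j=B_j^\flat+B_j^\sharp$ for each $j\le m$. This gives $2^m$ terms.

By (ii), a block of length $l$ and both of its parts have norm at most $(2\theta)^{l-s}$. Its flat part has norm at most $(2\theta)^l$. The total length of the blocks is $\ell-m$. So a term with fewer than $k_0$ sharp factors has norm at most
\[
(2\theta)^{\ell-m-k_0s}.
\]

Now let $T=B_1'X_1\cdots B_m'X_mB_{m+1}$ be a term with at least $k_0$ sharp factors, and condition on a good assignment. The $X_j$ are then independent and the blocks are fixed. Integrate $T^*T$ over the labels $1,2,\dots,m$ in turn. By Lemma \ref{lem:mix},
\[
\|\E'[T^*T]\|\le\prod_{j=1}^m\big\|\E'[X_j^*B_j'^*B_j'X_j]\big\|\le Cp^{-ck_0}.
\]
By \eqref{eq:kernel}, $A$ is a sum of at most $C$ terms $A'\otimes U'$. Here $A'$ is a fixed Hilbert--Schmidt operator on $L^2(\DD)$ and $U'$ is a unitary depending on $t$. Multiplying on the right by a unitary does not change a Hilbert--Schmidt norm. Hence
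\[
\E'\sum_{\pi\ne1}\|TA\|_{\rm HS}^2\le Cp^{-ck_0}\sum_\pi(\dim\pi)^2\le Cp^{\,n-ck_0}\to0 .
\]
The number of pairs $(\omega,\xi)$ does not depend on $p$. By Markov's inequality, with probability tending to one,
\begin{equation}\label{eq:labeled}
\|\Pi_{\omega,\xi}A\|\le2^{m+1}(2\theta)^{\ell-m-k_0s}\qquad\text{for all }\omega,\ \xi\text{ and }\pi\ne1 .
\end{equation}
Fix a $t$ for which this holds.

\underline{Removing the labels}

Fix $\omega$ with $m\ge1$. (If $m=0$, then $\Pi_{\omega,\xi}$ is already the unrestricted product.) Choose $\xi$ at random. Independently for each element of $\mathcal W$, give each of the labels $1,\dots,m$ probability $\eta\le1/m$, and give the label $0$ probability $z=1-m\eta$.

Consider a path with types $\omega$. By Lemma \ref{lem:once}, the $nm$ designated walls of its marked steps are distinct and separate no other step. Let $q$ be the number of further walls that separate some step. Then $q\le D$, where $D\ge2$ is a bound of size $O_R(\ell)$ independent of $\Gamma$. By \textbf{Sep}, all these walls are distinct in $\mathcal W$. So the path contributes to $\Pi_{\omega,\xi}$ with probability exactly $\eta^{nm}z^q$. Therefore
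\[
\E_\xi[\Pi_{\omega,\xi}A]=\eta^{nm}P(z),
\]
where $P$ is an operator-valued polynomial of degree at most $D$ with
\[
P(1)=A_{\omega_1}\cdots A_{\omega_\ell}A .
\]
For $0\le z\le1-D^{-2}$ we have $\eta\ge1/(mD^2)$. Chebyshev's extremal inequality, applied to real parts of matrix coefficients, gives
\[
\|P(1)\|\le\Big(\frac{1+D^{-1}}{1-D^{-1}}\Big)^{D}\max_{0\le z\le1-D^{-2}}\|P(z)\|
\le9\,(mD^2)^{nm}\max_\xi\|\Pi_{\omega,\xi}A\| .
\]
Insert \eqref{eq:labeled} and sum over the $3^\ell$ words. Since $m$ and $s$ are $O(\sqrt\ell)$, we obtain
\begin{equation}\label{eq:power}
\|A^{\ell+1}\|\le e^{O(\sqrt\ell\log\ell)}(6\theta)^\ell\le(7\theta)^\ell
\end{equation}
for large $\ell$. The size required of $\ell$ does not depend on $\Gamma$ or $Y$, because $k_0$ and $D$ do not.

\underline{Eigenvalues}

Suppose that a bundle \eqref{eq:bundle} has an eigenvalue $u(d-1-u)$ with $0\le u<\frac{d-1}2$. Let $f$ be a unit eigensection, viewed as a $K$-invariant vector. Its matrix coefficient at an element that moves $o$ a distance $r$ is the spherical function
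\[
\int_{S^{d-1}}(\cosh r-x_1\sinh r)^{-u}\,dx\ \ge\ e^{-ur},
\]
where $dx$ is the uniform probability measure. Hence $\langle A^{\ell+1}f,f\rangle\ge e^{-u(\ell+1)(R+1)}$. By \eqref{eq:power},
\[
u(\ell+1)(R+1)\ge\ell\big((\beta-2\e)R-\log7\big).
\]
For $R$ and $\ell$ large this gives $u\ge\beta-3\e$. The function $u(d-1-u)$ increases on $[0,\frac{d-1}2]$ and equals $\Lambda_d$ at $u=\beta$. Take $\e$ small and $L=\ell(R+1)$.
\end{proof}

\section{Bumping off a wall}

\begin{lem}\label{lem:continuity}
If $\Gamma$ satisfies \textbf{Sep}$(L)$ and $t,t'$ differ in one coordinate, then
\[
|\lambda(t)-\lambda(t')|\le\pi^2/L^2 .
\]
\end{lem}

\begin{proof}
Let the coordinate be the orbit of $v$. By \textbf{Sep}$(L)$, the wall $W_v$ projects to an embedded hypersurface $\Sigma\subset M_0$ with an embedded collar of radius $L$.

Compare the flat bundles \eqref{eq:bundle} for $t$ and $t'$. They are unitarily isomorphic over $M_0\setminus\Sigma$, since parallel transport there does not involve $t_v$. They are also unitarily isomorphic over the collar. Indeed, the collar retracts onto $\Sigma$, and $h_i(x,y)$ does not involve $t_v$ when $x,y\in W_v$. So the two holonomy representations of $\pi_1(\Sigma)$ agree.

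Let $f$ be an eigensection for $\lambda(t)$. Let $\phi$ be the function of $\dist(\cdot,\Sigma)$ that is $0$ up to $L/4$, is $\pi/2$ beyond $3L/4$, and is linear in between. Put $f_1=f\cos\phi$ and $f_2=f\sin\phi$. Then
\[
|f_1|^2+|f_2|^2=|f|^2,\qquad|\nabla f_1|^2+|\nabla f_2|^2=|\nabla f|^2+|\nabla\phi|^2|f|^2 .
\]
So one of $f_1,f_2$ has Rayleigh quotient at most $\lambda(t)+\pi^2/L^2$. The section $f_1$ is supported in the collar and $f_2$ is supported away from $\Sigma$. Either one can be moved to the bundle for $t'$ without changing its quotient. Thus $\lambda(t')\le\lambda(t)+\pi^2/L^2$, and the argument is symmetric.
\end{proof}

\section{Proof of Theorems \ref{thm:covers} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
We may assume $\e<1$. Put $\e'=\e/3$. Take $g$ and $L$ from Proposition \ref{prop:gap}, and increase $L$ so that $\pi^2/L^2\le\e'$. Choose $\Gamma$ satisfying \textbf{Sep}$(L)$ and let $M_0=\Gamma\backslash\HH^d$.

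Let $Y$ and $\lambda$ be given. There are infinitely many primes of $k$ with prime residue field. For each large one, Proposition \ref{prop:gap} provides $t^*$ with $\lambda(t^*)\ge\Lambda_d-\e'$. At the other extreme, $\lambda(0)=0$. This is because at $t=0$ the group $\Gamma$ acts on $S$ by conjugation, so $Y_0$ is disconnected.

Move from $t^*$ to $0$ by setting one coordinate at a time to zero. Let $t$ be the last point on the way with
\[
\lambda(t)>\lambda':=\min(\lambda,\Lambda_d-2\e').
\]
By Lemma \ref{lem:continuity}, $\lambda(t)\le\lambda'+\e'$. Hence $|\lambda(t)-\lambda|<\e$. Also $\lambda(t)>0$, so $Y_t$ is connected. Its degree over $Y$ is $|\SL_N(\F_p)|$, which is as large as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\lambda\in[0,\Lambda_d]$ and $\e>0$. Start from the manifold $M_0$ of Theorem \ref{thm:covers} and apply that theorem repeatedly. This gives a tower $\mathcal T$ in which every covering $M_{j+1}\to M_j$ has new bass note within $\e$ of $\lambda$. The number of eigenvalues of $M_j$ below $\lambda-\e$ is then independent of $j$, while the number up to $\lambda+\e$ exceeds $j$. So $|\lambda_{\ess}(\mathcal T)-\lambda|\le\e$.

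Conversely, the diameters in any tower tend to infinity. Cheng's theorem \cite{Cheng} bounds $\lambda_k(M_j)$ by the first Dirichlet eigenvalue of a ball of radius $\operatorname{diam}(M_j)/2k$ in $\HH^d$. This tends to $\frac{(d-1)^2}4$ as $j\to\infty$. For $d=4,5$ that number is $\Lambda_d$.
\end{proof}

\appendix

\section{Moving finitely many hypersurfaces off themselves}

\begin{prop}\label{prop:g}
Let $\mathcal F$ be a finite union of $\Gamma_0$-orbits of $k$-rational hyperplanes in $\HH^d$. There is $g\in\SO(Q,k)$ with $g\mathcal F\cap\mathcal F=\emptyset$.
\end{prop}

\begin{proof}
Choose normal vectors for the hyperplanes of $\mathcal F$ inside one $\OO$-lattice $\mathcal L$, so that their norms take finitely many values. After rescaling, we may assume that two norms are equal whenever their ratio is a square in $k$. If $g$ maps one of the hyperplanes to another, it then maps normal to normal up to sign. So it suffices to arrange, for each of these norms $b$, that no $e\in\mathcal L$ with $Q(e)=b$ has $ge\in\mathcal L$.

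For each $b$ there are infinitely many primes $\mathfrak q$ at which the anisotropic kernel of $Q$ over $k_{\mathfrak q}$ does not represent $b$. If $d+1$ is even, take primes at which $Q$ is split. If $d+1$ is odd, the kernel at almost every prime is $\langle\delta\rangle$, with $\delta=(-1)^{d/2}\det Q$. Now $b$ is totally positive, while $\delta$ takes both signs under the real embeddings of $k\neq\mathbb Q$. So $b\delta$ is not a square in $k$, and it is a non-square at infinitely many primes.

At such a prime, take a Witt decomposition $k_{\mathfrak q}^{d+1}=U_+\oplus U_-\oplus U_0$ with $U_0$ anisotropic, and a uniformizer $\varpi$. Let $g_j$ act by $\varpi^j$, $\varpi^{-j}$ and $1$ on the three summands. If $e$ and $g_je$ both lie in $\mathcal L_{\mathfrak q}$, then $e_+$ and $e_0$ are bounded and $e_-=O(|\varpi|^j)$. So $Q(e)=Q(e_0)+O(|\varpi|^j)$. The values $Q(e_0)$ lie in a compact set that does not contain $b$. Hence $Q(e)\ne b$ once $j$ is large.

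This property of $g_j$ depends only on the lattice $g_j^{-1}\mathcal L_{\mathfrak q}$, so it is an open condition. Use a different prime for each $b$, and conclude by weak approximation in $\SO(Q)$.
\end{proof}

\begin{thebibliography}{HPRT}\small

\bibitem[AW]{AW} N. Alon and F. Wei, \emph{The limit points of the top and bottom eigenvalues of regular graphs}, preprint, 2023.

\bibitem[BL]{BL} S. Ballas and D. D. Long, \emph{Constructing thin subgroups of $\SL(n+1,\R)$ via bending}, arXiv:1809.02689.

\bibitem[BC]{BC} N. Bergeron and L. Clozel, \emph{Quelques cons\'equences des travaux d'Arthur pour le spectre et la topologie des vari\'et\'es hyperboliques}, Invent. Math. 192 (2013), 505--532.

\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$}, Ann. of Math. 167 (2008), 625--642.

\bibitem[Bo]{Bowen} R. Bowen, \emph{Entropy-expansive maps}, Trans. Amer. Math. Soc. 164 (1972), 323--331.

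\bibitem[BLS]{BLS} M. Burger, J.-S. Li and P. Sarnak, \emph{Ramanujan duals and automorphic spectrum}, Bull. Amer. Math. Soc. 26 (1992), 253--257.

\bibitem[CGTV]{CGTV} C.-F. Chen, J. Garza-Vargas, J. Tropp and R. van Handel, \emph{A new approach to strong convergence}, arXiv:2405.16026.

\bibitem[CG]{CG} S. S. Chen and L. Greenberg, \emph{Hyperbolic spaces}, in Contributions to Analysis, Academic Press, 1974, 49--87.

\bibitem[Ch]{Cheng} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. 143 (1975), 289--297.

\bibitem[DGS]{DGS} P. Delsarte, J.-M. Goethals and J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata 6 (1977), 363--388.

\bibitem[Gl]{Gluck} D. Gluck, \emph{Character value estimates for non-semisimple elements}, J. Algebra 155 (1993), 221--237.

\bibitem[Go]{Gowers} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008), 363--387.

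\bibitem[HSW]{HSW} Y. He, T. Sun and Y. Wu, \emph{Ramanujan hyperbolic surfaces of large genus}, arXiv:2612.50608.

\bibitem[HM]{HM} W. Hide and M. Magee, \emph{Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. 198 (2023), 791--824.

\bibitem[HP]{HP} W. Hide and B. Petri, \emph{Limit points of uniform arithmetic bass notes}, arXiv:2412.15111.

\bibitem[HPRT]{HPRT} W. Hide, B. Petri, A. Roig-Sanchis and J. Thomas, \emph{Apollonian random manifolds and their bass notes}, arXiv:2512.13139.

\bibitem[JM]{JM} D. Johnson and J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete Groups in Geometry and Analysis, Birkh\"auser, 1987, 48--106.

\bibitem[Ka]{Katok} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem[KH]{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

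\bibitem[Ma]{Magee} M. Magee, \emph{The limit points of the bass notes of arithmetic hyperbolic surfaces}, arXiv:2403.00928.

\bibitem[MPvH]{MPvH} M. Magee, D. Puder and R. van Handel, \emph{Strong convergence of uniformly random permutation representations of surface groups}, arXiv:2504.08988.

\bibitem[MT]{MT} M. Magee and J. Thomas, \emph{Strongly convergent unitary representations of right-angled Artin groups}, arXiv:2308.00863.

\bibitem[Mi]{Millson} J. Millson, \emph{A remark on Raghunathan's vanishing theorem}, Topology 24 (1985), 495--498.

\bibitem[Sa]{Sarnak} P. Sarnak, \emph{Spectra of locally uniform geometries}, Chern Lectures, U.C. Berkeley, 2023.

\bibitem[SX]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991), 207--227.

\end{thebibliography}
\end{document}
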